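\documentclass[12pt,leqno]{article}
\usepackage{amsmath,amsthm,amssymb,mathrsfs}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{exa}[thm]{Example}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\def\R{\mathbb R}\def\E{\mathbb E}\def\P{\mathbb P}\def\Q{\mathbb Q}
\def\d{\mathrm d}\def\e{\mathrm e}\def\si{\sigma}\def\vv{\varepsilon}
\def\G{\mathscr G}\def\T{\mathscr T}\def\EE{\mathscr E}
\def\TV{\mathrm{TV}}\def\tm{t_{\mathrm{mix}}}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\sech}{sech}
\DeclareMathOperator{\diag}{diag}

\title{\bf Poincar\'e Inequalities and Cutoff for Kinetic Ising Models
with Asymmetric and Symmetric Couplings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\allowdisplaybreaks
\maketitle

\begin{abstract}
Glauber dynamics mixes rapidly when its coupling matrix is symmetric and has
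small operator norm. The proofs work with the Gibbs measure, and so do not
apply to asymmetric couplings, for which the invariant measure is unknown. We
remove the symmetry assumption. Under an explicit condition on the operator
norm, with arbitrary external fields, we prove that the variance approximately
tensorizes for the law at every time and for the invariant measure, with a
dimension-free constant. This gives a spectral gap, a mixing time $O(\log N)$,
and a mixing window of bounded length from every initial state. We deduce
cutoff for all coupling matrices of sufficiently small operator norm, and for
both the fully asymmetric and the usual Sherrington--Kirkpatrick model at
inverse temperature $\beta\le0.38$. The proof follows the conditional variance
of each spin given the past trajectories of all the other spins.
\end{abstract}

\noindent AMS subject Classification: 60J27, 60K35, 82C20, 82C44.\\
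\noindent Keywords: kinetic Ising model, non-reversible Glauber dynamics,
Sherrington--Kirkpatrick model, Poincar\'e inequality, mixing time, cutoff

\tableofcontents

\section{Introduction}

\subsection{Background on kinetic Ising models}

Let $\Omega=\{-1,1\}^N$. Write $\si^j$ for the configuration $\si$ with spin
$j$ reversed, $\si_{-j}$ for the family of spins other than $j$, and
$$D_jf(\si)=\frac{\si_j}{2}\big(f(\si)-f(\si^j)\big),\qquad
Df=(D_jf)_{1\le j\le N}.$$
Thus $f$ is affine in $\si_j$ with slope $D_jf$, and $D_jf$ does not depend on
$\si_j$.

For each $i$, let $h_i:\Omega\to\R$ be a local field which does not depend on
$\si_i$. Each site carries an independent Poisson clock of rate one. When the
clock at $i$ rings, $\si_i$ is replaced by a random sign with mean
$m_i=\tanh h_i$. The resulting Markov process $(X_t)_{t\ge0}$ has flip rates
$c_i=(1-\si_im_i)/2$, and its generator and square field are
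\begin{align}
Lf&=\sum_ic_i\big(f(\si^i)-f(\si)\big)=\sum_i(m_i-\si_i)D_if,\label{gen}\\
\Gamma f&=L(f^2)-2fLf=4\sum_ic_i(D_if)^2.\nonumber
\end{align}
Let $P_t=\e^{tL}$. All rates are positive, so there is a unique invariant
probability measure $\mu$.

The kinetic Ising model is the case
\begin{equation}\label{pair}
h_i(\si)=\sum_jJ_{ij}\si_j+b_i,\qquad J\in\R^{N\times N},\quad J_{ii}=0,\quad
b\in\R^N.
\end{equation}
If $J$ is symmetric, the process is reversible and $\mu$ is the Ising Gibbs
measure. Otherwise $\mu$ is a non-equilibrium steady state, and in general
there is no formula for it. Asymmetric couplings are the natural choice for
networks of neurons. The standard example is the asymmetric
Sherrington--Kirkpatrick (SK) model, in which the $J_{ij}$, $i\ne j$, are
independent $\mathcal N(0,\beta^2/N)$ variables; see \cite{CS,MS}.

With the total variation distance normalized to lie in $[0,1]$, put
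$$d_\si(t)=\|\delta_\si P_t-\mu\|_{\TV},\qquad
t_\si(\vv)=\inf\{t\ge0:d_\si(t)\le\vv\},$$
and let $d(t)$ and $\tm(\vv)$ be the maxima of these quantities over $\si$. A
sequence of processes has \emph{cutoff} if $\tm(\vv)/\tm(1-\vv)\to1$ for every
$\vv\in(0,\frac12)$. Throughout, $|\cdot|$ is the Euclidean norm of a vector,
and $\|\cdot\|$, $\|\cdot\|_{HS}$ are the operator and Hilbert--Schmidt norms
of a matrix.

We answer two questions affirmatively. First, does a small value of $\|J\|$
imply a dimension-free Poincar\'e inequality and $O(\log N)$ mixing when $J$
is not symmetric? Second, do the SK models, symmetric or not, have cutoff at a
fixed high temperature?

\subsection{Related works}

\subsubsection{Poincar\'e inequalities and rapid mixing}

The classical criteria that do not need reversibility go back to Dobrushin;
see \cite[Chapter I]{Lig}, and \cite{Hay,DGJ} for versions with general matrix
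norms. They involve the absolute values of the influences between spins. In
the SK models the matrix $(|J_{ij}|)$ has norm of order $\beta\sqrt N$, so
these criteria require $\beta=O(N^{-1/2})$.

For symmetric $J$, cancellations between the couplings were exploited by
Bauerschmidt and Bodineau \cite{BB} and by Eldan, Koehler and Zeitouni
\cite{EKZ}, under the condition that the spectrum of $J$ has width less than
one. Optimal mixing under this condition is proved in \cite{AJKPV1,CE}. It
corresponds to $\beta<1/4$ in the SK model, a range extended to about $0.295$
in \cite{AKV}. Interactions of higher order are treated in \cite{ABXY,AJKPV2}.
All these arguments decompose, tilt or condition the Gibbs measure. For
asymmetric spin glasses, the large deviation results of \cite{BG,Gru} describe
the limit $N\to\infty$ on bounded time intervals, and do not control the
mixing time.

Theorem \ref{T1} gives a condition of spectral type which makes no reference
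to $\mu$. It covers every model \eqref{pair} with $\|J\|\le0.46$, and it
reduces to the optimal condition $\|J\|<1$ in the mean-field limit. For
symmetric $J$ we do not claim to enlarge the range in which a spectral gap is
known. What is new in that case is that the Poincar\'e inequality holds for
the law at every finite time, with the actual flip rates.

\subsubsection{Cutoff for Glauber dynamics}

Cutoff was proved for the Curie--Weiss model by Levin, Luczak and Peres
\cite{LLP}, and by Lubetzky and Sly for lattices \cite{LS1} and for graphs of
bounded degree at high temperature \cite{LS2}. These proofs use a
low-dimensional reduction or the locality of the interaction, and the SK
models have neither.

Salez \cite{Sal1,Sal2} and Pedrotti and Salez \cite{PS} showed that
Poincar\'e inequalities for the laws $\delta_\si P_t$ control the length of
the mixing window. They obtain such inequalities from curvature bounds, which
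for spin systems are verified under conditions on the absolute values of the
couplings. We use their principle, in a form based on the $\chi^2$-divergence,
and claim no novelty for that step. Our contribution is the inequality to
which it is applied. To our knowledge, Theorems \ref{T3} and \ref{T4} are the
first cutoff results for Glauber dynamics under an operator norm condition and
for the Ising SK models at fixed $\beta>0$.

\paragraph{Outline}
Section 2 deals with general local fields. We prove the Poincar\'e
inequalities in Theorem \ref{T1}, and bound the mixing time and the mixing
window in Theorem \ref{T2}. In Section 3 we show that the mixing time
diverges, and hence that cutoff occurs, for couplings of small norm (Theorem
\ref{T3}) and for the SK models (Theorem \ref{T4}). Two estimates needed for
these lower bounds are proved in Section 4.

\section{General local fields}

Define the signed matrix
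$$S_{ij}(\si)=\tfrac12\sinh\big(2D_jh_i(\si)\big).$$
Let $s=\max_\si\|S(\si)\|$, and let $\kappa$ be the largest Euclidean norm of
a row or a column of any $S(\si)$. In the model \eqref{pair} we have
$S_{ij}=\frac12\sinh(2J_{ij})$, which is close to $J_{ij}$ when the entries
are small. Our assumption is the following.

\begin{enumerate}
\item[{\bf (A)}] $\rho:=1-s-\frac85\kappa^2>0$.
\end{enumerate}

No bound on the size of the fields is imposed, so the flip rates may be
arbitrarily small.

\subsection{Poincar\'e inequalities for $\nu P_t$ and $\mu$}

For a probability measure $\nu$ on $\Omega$, set
$$\EE_\nu(f)=\sum_j\nu\big(\Var_\nu(f\,|\,\si_{-j})\big).$$
Each edge $\{\si,\si^j\}$ of the cube contributes
$\frac{\nu(\si)\nu(\si^j)}{\nu(\si)+\nu(\si^j)}(f(\si)-f(\si^j))^2$, with
$0/0=0$. Hence $\EE_\nu(f)$ is continuous in $\nu$. Let $\T_\rho$ be the set
of all $\nu$ for which
$$\rho\Var_\nu(f)\le\EE_\nu(f),\qquad f:\Omega\to\R.$$
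This set is closed. Since $\rho\le1$, the Efron--Stein inequality shows that
it contains all product measures, and in particular all Dirac masses.

\begin{thm}\label{T1}
Assume {\bf (A)}.
\begin{enumerate}
\item[$(1)$] If $\nu\in\T_\rho$, then $\nu P_t\in\T_\rho$ for all $t\ge0$.
Moreover, $\mu\in\T_\rho$.
\item[$(2)$] Every $\nu\in\T_\rho$ satisfies
\begin{equation}\label{PI}
\rho\Var_\nu(f)\le\min\big\{\nu(\Gamma f),\ \nu(|Df|^2)\big\},\qquad
f:\Omega\to\R.
\end{equation}
In particular, \eqref{PI} holds for $\nu=\mu$ and for $\nu=\delta_\si P_t$,
for all $\si\in\Omega$ and $t\ge0$.
\end{enumerate}
\end{thm}

\begin{rem}\label{R1}
Let $r=\max_\si\|(D_jh_i(\si))_{i,j}\|$, so that $r=\|J\|$ in the model
\eqref{pair}. The operator norm is submultiplicative for the entrywise
product. Expanding $\sinh$ therefore gives $\kappa\le s\le\frac12\sinh(2r)$.
It follows that {\bf (A)} holds, with $\rho>1/40$, whenever $r\le0.46$.
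\end{rem}

\begin{rem}
The usual route to a Poincar\'e inequality for $\delta_\si P_t$ is to
differentiate $P_u\Gamma P_{t-u}f$ in $u$; see \cite{BGL}. This produces the
quantities $Lc_j$, which can be of order $\sqrt N$ in the SK models. In the
proof below, the weight $c_j$ is replaced by the conditional variance of spin
$j$ given the past of the other spins. The generator is then never applied to
the rates.
\end{rem}

\begin{proof}
We begin with (2). Let $y_j=\E_\nu[\si_j\,|\,\si_{-j}]$. Since $m_j$ and
$D_jf$ are functions of $\si_{-j}$,
$$\EE_\nu(f)=\sum_j\nu\big((1-y_j^2)(D_jf)^2\big),\qquad
\nu(\Gamma f)=\sum_j\nu\big(2(1-m_jy_j)(D_jf)^2\big).$$
So \eqref{PI} follows from the elementary inequality
\begin{equation}\label{el1}
(1-x^2)+(1-m^2)\le2(1-mx),\qquad x,m\in[-1,1].
\end{equation}
We shall also need
\begin{equation}\label{el2}
(1-x^2)^2\le\tfrac{32}{27}(1-|x|)\le\tfrac35\cdot2(1-mx),\qquad x,m\in[-1,1],
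\end{equation}
which holds because $(1-x)(1+x)^2\le32/27$ on $[0,1]$. The proof of (1) has
four steps.

(i) \emph{The influence matrix.} Put $A_{ij}=D_jm_i$, so that $A_{ii}=0$. The
identity $\tanh p-\tanh q=\sinh(p-q)\sech p\sech q$ gives
\begin{equation}\label{AB}
A_{ij}=\sech(h_i)\,B_{ij},\qquad B_{ij}(\si):=S_{ij}(\si)\sech h_i(\si^j).
\end{equation}
We have $|\sech'|\le\frac12$ and
$|h_i(\si^j)-h_i(\si)|=2|D_jh_i|\le2|S_{ij}|$. Hence
$|B_{ij}-\sech(h_i)S_{ij}|\le S_{ij}^2$. All row and column sums of
$(S_{ij}^2)$ are at most $\kappa^2$, and $\sech^2h_i=1-m_i^2=4c_i(1-c_i)$. By
the Schur test and \eqref{AB}, we obtain for all $\si$ and $j$
\begin{equation}\label{AB2}
\|B\|\le s+\kappa^2,\qquad
\sum_i\frac{A_{ij}^2}{4c_i}=\sum_i(1-c_i)B_{ij}^2\le\kappa^2.
\end{equation}

(ii) \emph{Hiding one spin.} Fix $\nu\in\T_\rho$, $t>0$ and $f$. Let
$\tau=t/k$, with $k$ so large that $K=I+\tau L$ is a Markov kernel, and let
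$(Y_n)_{0\le n\le k}$ be the chain with kernel $K$ and initial law $\nu$. At
most one spin flips in each step. In this proof, the constants in $O(\cdot)$
may depend on $N$, $t$, $f$ and the fields, but not on $k$, $n$ or the
trajectory.

Set $u_n=K^{k-n}f$ and $M_n=u_n(Y_n)$. Then $(M_n)$ is a martingale,
$\|u_n\|_\infty\le\|f\|_\infty$ and $u_{n+1}-u_n=O(\tau)$. Therefore
\begin{equation}\label{dM}
\E(M_{n+1}-M_n)^2=\tau\,\E\,\Gamma u_n(Y_n)+O(\tau^2).
\end{equation}
For each site $j$, let $\G^j_n$ be the $\si$-field generated by
$(Y_0)_{-j},\dots,(Y_n)_{-j}$, and define
$$\bar M^j_n=\E[M_n\,|\,\G^j_n],\qquad
V^j_n=\E\Var(M_n\,|\,\G^j_n)=\E M_n^2-\E(\bar M^j_n)^2.$$
Since $\bar M_n^j=\E[M_k\,|\,\G_n^j]$ is a martingale for $(\G_n^j)$,
\begin{equation}\label{dV}
V^j_{n+1}-V^j_n=\E(M_{n+1}-M_n)^2-\E(\bar M^j_{n+1}-\bar M^j_n)^2.
\end{equation}

Fix $n$. From now on, functions on $\Omega$ are evaluated at $\si=Y_n$. Write
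$\E^j=\E[\,\cdot\,|\,\G^j_n]$ and
$$v_i=D_iu_n,\qquad x_j=\E^j\si_j,\qquad a_j=1-x_j^2.$$
Let $i\ne j$. Given $\G_n^j$, spin $i$ flips in the next step with probability
$\tau\E^jc_i$. Such a flip changes $u_n$ by $-2\si_iv_i$. By Bayes' formula,
on this event
$$\bar M^j_{n+1}-\bar M^j_n
=\frac{\E^j[c_i(u_n-2\si_iv_i)]}{\E^jc_i}-\E^ju_n+O(\tau)
=\zeta_{ij}+O(\tau),$$
where
$$\zeta_{ij}=\frac{\E^j[\gamma_{ij}-2c_i\si_iv_i]}{\E^jc_i},\qquad
\gamma_{ij}=\Cov(c_i,u_n\,|\,\G^j_n).$$
Both $c_i$ and $u_n$ are affine in $\si_j$ with $\G^j_n$-measurable
coefficients, and $D_jc_i=-\frac12\si_iA_{ij}$. Thus
$$\gamma_{ij}=-\tfrac12\si_iA_{ij}a_jv_j.$$
The Cauchy--Schwarz inequality gives
\begin{equation}\label{CS}
\begin{split}
(\E^jc_i)\,\zeta_{ij}^2
&\le\E^j\Big[\frac{(\gamma_{ij}-2c_i\si_iv_i)^2}{c_i}\Big]\\
&=\E^j\Big[4c_iv_i^2+2v_iA_{ij}a_jv_j+\frac{A_{ij}^2}{4c_i}a_j^2v_j^2\Big].
\end{split}
\end{equation}
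The remaining possibility is that no spin other than $j$ flips. It has
conditional probability $1-O(\tau)$. Given $\G^j_n$, the increment of
$\bar M^j$ takes a single value on this event, and this value is $O(\tau)$
because the increment is bounded and centered. Consequently,
$$\E(\bar M^j_{n+1}-\bar M^j_n)^2
=\tau\sum_{i\ne j}\E\big[(\E^jc_i)\,\zeta_{ij}^2\big]+O(\tau^2).$$
Insert this, \eqref{dM} and \eqref{CS} in \eqref{dV}. The terms $4c_iv_i^2$
with $i\neq j$ cancel, and we are left with
\begin{equation}\label{key}
V^j_{n+1}-V^j_n\ge\tau\,\E\Big[4c_jv_j^2-2\sum_iv_iA_{ij}a_jv_j
-a_j^2v_j^2\sum_i\frac{A_{ij}^2}{4c_i}\Big]-O(\tau^2).
\end{equation}

(iii) \emph{Summing over the hidden spin.} The expectation in \eqref{key} is
unconditional, so we may sum over $j$ inside it and use the operator norm. By
\eqref{AB}, \eqref{AB2}, $a_j^2\le a_j$ and \eqref{el1},
\begin{align*}
2\sum_{i,j}v_iA_{ij}a_jv_j
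&\le(s+\kappa^2)\sum_j\big(1-m_j^2+a_j^2\big)v_j^2\\
&\le(s+\kappa^2)\sum_j2(1-m_jx_j)v_j^2.
\end{align*}
By \eqref{AB2} and \eqref{el2},
$$\sum_ja_j^2v_j^2\sum_i\frac{A_{ij}^2}{4c_i}
\le\tfrac35\kappa^2\sum_j2(1-m_jx_j)v_j^2.$$
Since $m_j$ and $v_j$ are $\G^j_n$-measurable,
$\E[2(1-m_jx_j)v_j^2]=\E[4c_jv_j^2]$. Hence \eqref{key} and \eqref{dM} yield
\begin{equation}\label{key2}
\sum_j(V^j_{n+1}-V^j_n)\ge\rho\,\E(M_{n+1}-M_n)^2-O(\tau^2).
\end{equation}

(iv) \emph{Conclusion.} At the initial time,
$\sum_jV_0^j=\EE_\nu(u_0)\ge\rho\Var(M_0)$. At the final time,
$\sum_jV_k^j\le\EE_{\nu K^k}(f)$, because $(Y_k)_{-j}$ is $\G^j_k$-measurable
and further conditioning decreases the expected conditional variance. Summing
\eqref{key2} over $n$, we get
$$\rho\Var_{\nu K^k}(f)=\rho\Var(M_k)\le\EE_{\nu K^k}(f)+O(\tau).$$
As $k\to\infty$ we have $K^k\to P_t$, so $\nu P_t\in\T_\rho$. Finally,
$\mu=\lim_{t\to\infty}\delta_\si P_t$ belongs to the closed set $\T_\rho$.
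\end{proof}

\subsection{Exponential ergodicity and the mixing window}

For $\eta\ll\nu$, write $\chi^2(\eta|\nu)=\Var_\nu(\d\eta/\d\nu)$.

\begin{thm}\label{T2}
Assume {\bf (A)}.
\begin{enumerate}
\item[$(1)$] For all $t\ge0$, $f:\Omega\to\R$, $\nu\in\T_\rho$ and
$\eta\ll\nu$,
$$\Var_\mu(P_tf)\le\e^{-\rho t}\Var_\mu(f),\qquad
\chi^2(\eta P_t|\nu P_t)\le\e^{-\rho t}\chi^2(\eta|\nu).$$
\item[$(2)$] For all $t\ge0$, $d(t)\le\e N^{3/2}\e^{-\rho t/2}$. Hence
$$\tm(\vv)\le\rho^{-1}\big(3\log N+2\log(\e/\vv)\big).$$
\item[$(3)$] For all $\si\in\Omega$ and $\vv\in(0,\frac12)$,
$$t_\si(\vv)-t_\si(1-\vv)\le\frac3\rho\log\frac1\vv.$$
The same bound holds for $\tm(\vv)-\tm(1-\vv)$.
\end{enumerate}
\end{thm}

\begin{proof}
(1) The first bound follows from
$\frac{\d}{\d t}\Var_\mu(P_tf)=-\mu(\Gamma P_tf)$ and \eqref{PI}. For $t>0$
the measure $\nu_t=\nu P_t$ has full support. Put $g_t=\d(\eta P_t)/\d\nu_t$.
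The forward equations and Theorem \ref{T1} give
$$\frac{\d}{\d t}\Var_{\nu_t}(g_t)=\nu_t\big(2g_tLg_t-L(g_t^2)\big)
=-\nu_t(\Gamma g_t)\le-\rho\Var_{\nu_t}(g_t).$$
Also $\Var_{\nu_t}(g_t)\le\chi^2(\eta|\nu)$ for every $t>0$, by Jensen's
inequality. Integrating from a positive time, and letting that time tend to
zero, proves the second bound.

Before proving (2) and (3), we record a consequence. Let
$\nu,\nu'\in\T_\rho$, and suppose that $\alpha=1-\|\nu-\nu'\|_{\TV}>0$. The
probability measure $\eta=(\nu\wedge\nu')/\alpha$ has density at most
$1/\alpha$ with respect to both $\nu$ and $\nu'$. So both $\chi^2(\eta|\nu)$
and $\chi^2(\eta|\nu')$ are at most $1/\alpha$. The total variation distance
is at most $\frac12\sqrt{\chi^2}$. Thus (1) and the triangle inequality
through $\eta P_t$ give
\begin{equation}\label{merge}
\|\nu P_t-\nu'P_t\|_{\TV}\le\alpha^{-1/2}\e^{-\rho t/2}.
\end{equation}

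(2) With probability $1/(\e N)$, the only ring in $[0,1/N]$ is a single ring
at site $j$. On this event the processes started from $\si$ and $\si^j$ have
the same law at time $1/N$. So \eqref{merge} applies to $\delta_\si P_{1/N}$
and $\delta_{\si^j}P_{1/N}$ with $\alpha\ge1/(\e N)$. As $\rho\le1$,
$$\|\delta_\si P_t-\delta_{\si^j}P_t\|_{\TV}\le\e\sqrt N\,\e^{-\rho t/2}$$
for $t\ge1/N$. For smaller $t$ the right side exceeds one. Any two
configurations are joined by at most $N$ flips, and $\mu$ is a mixture of the
measures $\delta_{\si'}P_t$. This proves (2).

(3) Apply \eqref{merge} to $\nu=\delta_\si P_{t_\si(1-\vv)}$ and $\nu'=\mu$.
Here $\alpha\ge\vv$, and $\vv^{-1/2}\e^{-\rho t/2}=\vv$ for
$t=\frac3\rho\log\frac1\vv$. The last assertion follows by taking maxima over
$\si$.
\end{proof}

\begin{exa}
Consider \eqref{pair} with $|J_{ij}|\le C/N$. This includes finitely many
populations with non-reciprocal mean-field interactions. Then
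$\rho=1-\|J\|+O(1/N)$, so Theorems \ref{T1} and \ref{T2} hold with
dimension-free constants for large $N$ as soon as $\limsup_N\|J\|<1$. The
constant $1$ cannot be increased, since the Curie--Weiss model
$J_{ij}=\beta/N$, $b=0$, mixes exponentially slowly for $\beta>1$; see
\cite{LLP}.
\end{exa}

\section{Cutoff for pair interactions}

In this section the fields are given by \eqref{pair}. By Theorem \ref{T2}(3),
a sequence of models with $\rho$ bounded away from zero has cutoff as soon as
its mixing time tends to infinity. We prove such lower bounds using the mean
configuration
$$F_t(\si)=\E_\si X_t\in\R^N,\qquad
R_t=\max_{\si,\si'}|F_t(\si)-F_t(\si')|.$$

\begin{lem}\label{L1}
Assume {\bf (A)}. If $R_t>0$, then $d(t)\ge1-32/(\rho R_t^2)$. Moreover, for
every probability measure $\nu$ on $\Omega$,
\begin{equation}\label{Rt}
R_t^2\ge2\sum_i\Var_\nu(P_t\si_i).
\end{equation}
\end{lem}

\begin{proof}
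There is $\si$ such that $F_t(\si)$ is at distance at least $R_t/2$ from the
mean of $\mu$. So there is a linear function $f$ with $|Df|=1$ whose means
under $\delta_\si P_t$ and $\mu$ differ by at least $R_t/2$. By \eqref{PI},
its variance under either measure is at most $1/\rho$. Chebyshev's inequality
at the midpoint of the two means gives the first claim. The right side of
\eqref{Rt} is the average of $|F_t(\si)-F_t(\si')|^2$ under $\nu\otimes\nu$.
\end{proof}

\subsection{Couplings of small operator norm}

\begin{thm}\label{T3}
There is a universal constant $r_0>0$ with the following property. If
$\|J\|\le r_0$, then for every $b\in\R^N$ and $\vv\in(0,\frac12)$,
$$\frac13\log\frac{\vv N}{32}\le\tm(1-\vv)\le\tm(\vv)
\le\tm(1-\vv)+6\log\frac1\vv.$$
Thus every sequence of such models with $N\to\infty$ has cutoff, at a time of
order $\log N$ and with a window of bounded length.
\end{thm}

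\begin{rem}
The matrix $J$ need not be symmetric, sparse or of one sign. The restriction
to $\|J\|\le r_0$, rather than {\bf (A)}, comes only from the lower bound on
the mixing time.
\end{rem}

\begin{proof}
Choose $r_0$ so small that Lemma \ref{L2} below applies and, by Remark
\ref{R1}, $\rho\ge\frac12$. Let $\lambda$ be the uniform measure on $\Omega$.
Expand $u=P_t\si_i$ as $\sum_U\hat u(U)\prod_{j\in U}\si_j$, where $U$ runs
over the subsets of $\{1,\dots,N\}$. Integrating \eqref{second} against
$\lambda$ gives
$$\e^{-3t}\le\sum_U\big(|U|-5|U|(|U|-1)\big)\hat u(U)^2\le\Var_\lambda(u).$$
By Lemma \ref{L1}, $R_t^2\ge2N\e^{-3t}$ and $d(t)\ge1-32\e^{3t}/N$. This is
the lower bound. The other assertions follow from Theorem \ref{T2}.
\end{proof}

\subsection{The Sherrington--Kirkpatrick models}

Let $b=0$, and let $J_{ij}$ have law $\mathcal N(0,\beta^2/N)$ for $i\ne j$.
In the \emph{asymmetric} model all these variables are independent. In the
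\emph{symmetric} model they are independent for $i<j$, and $J_{ji}=J_{ij}$.
Put
$$\rho_\beta=1-2\beta-\tfrac85\beta^2,\qquad
\beta_0=\frac{\sqrt{65}-5}{8}=0.382\ldots,$$
so that $\rho_\beta>0$ for $0<\beta<\beta_0$.

\begin{thm}\label{T4}
Let $0<\beta<\beta_0$ and $\vv\in(0,\frac12)$. In either model, the following
assertions hold with probability tending to one as $N\to\infty$.
\begin{enumerate}
\item[$(1)$] Condition {\bf (A)} holds with $\rho\ge\frac45\rho_\beta$. Hence
so do the conclusions of Theorems \ref{T1} and \ref{T2}.
\item[$(2)$] The dynamics has cutoff with a bounded window:
\begin{gather*}
\frac15\log N\le\tm(1-\vv)\le\tm(\vv)\le\frac4{\rho_\beta}\log N,\\
\tm(\vv)-\tm(1-\vv)\le\frac4{\rho_\beta}\log\frac1\vv.
\end{gather*}
\end{enumerate}
\end{thm}

\begin{rem}
Since {\bf (A)} does not involve $b$, assertion (1) and the upper bounds in
(2) hold simultaneously for all external fields. We do not expect $\beta_0$ to
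be optimal in either model. We also do not identify the location of the
cutoff, or prove a log-Sobolev inequality for the asymmetric steady state.
\end{rem}

\begin{proof}
(1) In both models $\|J\|\to2\beta$ in probability; see
\cite[Chapter 5]{BS}. By the $\chi^2$ and Gaussian tail bounds, the largest
Euclidean norm of a row or column of $J$ tends to $\beta$, and
$\max_{i,j}|J_{ij}|\to0$, in probability. On the event
$\max_{i,j}|J_{ij}|\le1$ we have $|S_{ij}-J_{ij}|\le|J_{ij}|^3$. So
$\|S-J\|\to0$ by the Schur test. Hence $s\to2\beta$, $\kappa\to\beta$ and
$\rho\to\rho_\beta$ in probability.

(2) The upper bounds follow from (1) and Theorem \ref{T2}. For the lower
bound, Lemma \ref{L1} shows that it suffices to prove $R_t\to\infty$ in
probability for $t=\frac15\log N$.

In the symmetric model, $L$ is self-adjoint on $L^2(\mu)$, $\mu(\si_i)=0$, and
$\E_\mu[\si_i\,|\,\si_{-i}]=m_i$. Hence
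$-\mu(\si_iL\si_i)=\mu(1-m_i^2)\le1$. Jensen's inequality for the spectral
measure of $\si_i$ gives $\Var_\mu(P_t\si_i)\ge\e^{-2t}$. By \eqref{Rt},
$R_t^2\ge2N\e^{-2t}=2N^{3/5}$.

In the asymmetric model, fix $\si$. Lemma \ref{L3} below and Jensen's
inequality give
$$\E\big(N^{-1}\langle\si,F_t(\si)\rangle-\e^{-t}\big)^2
\le C(\log N)^2N^{-1/2}=o(\e^{-2t}).$$
So $|F_t(\si)|\ge\frac12\sqrt N\,\e^{-t}$ with probability tending to one.
Since $b=0$, we have $F_t(-\si)=-F_t(\si)$. Therefore $R_t\ge N^{3/10}$ on
that event.
\end{proof}

\section{Appendix}

\subsection{A lower bound for the gradient}

Write $D^2u=(D_jD_ku)_{j,k}$. This matrix is symmetric and has zero diagonal.

\begin{lem}\label{L2}
There is a universal constant $r_0>0$ such that, in the model \eqref{pair}
with $\|J\|\le r_0$, the function $u=P_t\si_l$ satisfies
\begin{equation}\label{second}
|Du|^2-5\|D^2u\|_{HS}^2\ge\e^{-3t}
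\end{equation}
everywhere on $\Omega$, for all $t\ge0$ and $1\le l\le N$.
\end{lem}

\begin{proof}
Let $r=\|J\|\le1$, and let $C$ denote universal constants. Every row and
column of $J$ has norm at most $r$. By \eqref{AB}, \eqref{AB2} and Remark
\ref{R1}, $\|A\|\le Cr$. Put $v=Du$ and $w=D^2u$. We use the rules
$$D_j(fg)=fD_jg+(D_jf)\,g(\si^j),\qquad g(\si^j)=g-2\si_jD_jg,$$
$$(\partial_t-L)(g^2)=2g\,(\partial_t-L)g-\Gamma g.$$

Applying $D_j$ to $\partial_tu=Lu$ and using \eqref{gen}, we find
\begin{equation}\label{v}
\begin{split}
(\partial_t-L)v_j&=-v_j+\sum_iA_{ij}v_i(\si^j)\\
&=-v_j+\sum_iA_{ij}(v_i-2\si_jw_{ij}).
\end{split}
\end{equation}
Since $\sum_j\Gamma v_j\le4\|w\|_{HS}^2$, it follows that
\begin{equation}\label{v2}
(\partial_t-L)|v|^2\ge-(2+Cr)|v|^2-(4+Cr)\|w\|_{HS}^2.
\end{equation}

Now let $k\ne j$, and write $A_{ijk}=D_jD_km_i$ and $\si^{jk}=(\si^j)^k$.
Applying $D_k$ to the first line of \eqref{v} gives
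\begin{align*}
(\partial_t-L)w_{jk}
&=-2w_{jk}+\sum_i\big[A_{ik}w_{ij}(\si^k)+A_{ij}w_{ik}(\si^j)
+A_{ijk}v_i(\si^{jk})\big]\\
&=-2w_{jk}+E_{jk}+\sum_iG_{ijk}D_iw_{jk},
\end{align*}
where
\begin{align*}
E_{jk}&=\sum_i\big[A_{ik}w_{ij}+A_{ij}w_{ik}
+A_{ijk}(v_i-2\si_jw_{ij}-2\si_kw_{ik})\big],\\
G_{ijk}&=-2\si_jA_{ij}-2\si_kA_{ik}+4\si_j\si_kA_{ijk}
=m_i(\si^{jk})-m_i(\si).
\end{align*}
For $|y|\le4$ we have $\sech^2(h_i+y)\le C\sech^2h_i\le4Cc_i$. Hence
$|G_{ijk}|\le Cc_i(|J_{ij}|+|J_{ik}|)$, and completing the square gives
\begin{equation}\label{G}
2w_{jk}\sum_iG_{ijk}D_iw_{jk}-\Gamma w_{jk}
\le w_{jk}^2\sum_i\frac{G_{ijk}^2}{4c_i}\le Cr^2w_{jk}^2.
\end{equation}

Set $E_{jj}=0$. We claim that
\begin{equation}\label{E}
\|E\|_{HS}\le Cr\big(|v|+\|w\|_{HS}\big).
\end{equation}
The first two terms of $E_{jk}$ contribute at most $2\|A\|\|w\|_{HS}$. Next,
$A_{ijk}$ is $J_{ij}J_{ik}$ times an average of $\tanh''$ over points within
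distance $2|J_{ij}|+2|J_{ik}|$ of $h_i$. Thus
$|A_{ijk}|\le|J_{ij}||J_{ik}|$, and
$$\big|A_{ijk}-J_{ij}J_{ik}\tanh''h_i\big|
\le C\big(J_{ij}^2|J_{ik}|+|J_{ij}|J_{ik}^2\big).$$
Let $J^{(1)}=(|J_{ij}|)$ and $J^{(2)}=(J_{ij}^2)$. The Schur test gives
$\|J^{(2)}\|\le r^2$. The term $\sum_iA_{ijk}v_i$ therefore contributes at
most
$$\big\|J^{\mathsf T}\diag(v_i\tanh''h_i)\,J\big\|_{HS}
+C\|J^{(2)}\|\,\big\|\diag(|v_i|)\,J^{(1)}\big\|_{HS}\le Cr^2|v|.$$
Finally, for fixed $j$, the Minkowski and Cauchy--Schwarz inequalities give
$$\Big(\sum_{k\ne j}\Big(\sum_iA_{ijk}w_{ij}\Big)^2\Big)^{1/2}
\le r\sum_i|J_{ij}||w_{ij}|\le r^2\Big(\sum_iw_{ij}^2\Big)^{1/2}.$$
The term with $A_{ijk}w_{ik}$ is bounded in the same way. This proves
\eqref{E}.

By \eqref{G} and \eqref{E},
$$(\partial_t-L)\|w\|_{HS}^2\le-(4-Cr)\|w\|_{HS}^2+Cr|v|^2.$$
Combine this with \eqref{v2}. For small $r$, the function
$\Psi_t=|v|^2-5\|w\|_{HS}^2$ satisfies
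$$(\partial_t-L)\Psi_t\ge-(2+Cr)|v|^2+(16-Cr)\|w\|_{HS}^2\ge-3\Psi_t.$$
Hence $\e^{3t}\Psi_t\ge P_t\Psi_0=1$.
\end{proof}

\subsection{The overlap with the initial state}

In the asymmetric SK model, the autocorrelation with the initial state is
known from the mean-field theory \cite{CS} to be $\e^{-t}$ in the limit
$N\to\infty$. We need an error bound that is useful for $t$ of order $\log N$,
and we obtain it by a cavity argument.

\begin{lem}\label{L3}
Consider the asymmetric SK model with $b=0$ and any $\beta>0$, started from a
fixed $\si\in\Omega$. Let $\E$ average over both the couplings and the
dynamics. There is a constant $C=C(\beta)$ such that
$$\E\big(N^{-1}\langle\si,X_t\rangle-\e^{-t}\big)^2\le C(1+t)^2N^{-1/2},
\qquad t\ge0.$$
\end{lem}

\begin{proof}
We may assume $N\ge2$. Fix a set $I=\{i,i'\}$ of two sites. Let $\P$ be the
joint law of the trajectory on $[0,t]$ and of the columns of $J$ with index
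outside $I$. Let $\Q$ be the corresponding law when the two columns with index
in $I$ are replaced by zero.

The likelihood of a trajectory is a product over the sites, and the factor of
site $k$ involves only row $k$ of $J$. Since the entries of $J$ are
independent,
$$\frac{\d\P}{\d\Q}=\prod_kZ_k,\qquad
Z_k=\int\e^{\ell_k(\xi)}\,\pi_k(\d\xi).$$
Here $\pi_k$ is the Gaussian law of $\xi=(J_{kl})_{l\in I\setminus\{k\}}$, and
$$\ell_k(\xi)=\int_0^t\log\frac{c_k^\xi}{c_k^0}(X_{u-})\,\d n_k(u)
-\int_0^t(c_k^\xi-c_k^0)(X_u)\,\d u,$$
where $n_k$ counts the flips of spin $k$, and $c_k^\xi$ is its flip rate when
these couplings equal $\xi$.

Both $c_k$ and $\log c_k$ have bounded first and second derivatives as
functions of the field. So the gradient and the Hessian of $\ell_k$ are
bounded by $C\Lambda_k$, where $\Lambda_k=1+t+n_k(t)$. As $\ell_k(0)=0$ and
$\pi_k$ is centered, $|\pi_k(\ell_k)|\le C\Lambda_k/N$. Jensen's inequality
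and Gaussian concentration then give
$$|\log Z_k|\le C\Lambda_k^2/N.$$
The measure $Z_k\Q$ is a probability measure: it describes the system in which
the deleted couplings are restored in row $k$ only. Under both $\Q$ and
$Z_k\Q$, the variable $n_k(t)$ is dominated by a Poisson variable of mean $t$,
so the fourth moment of $\Lambda_k$ is at most $C(1+t)^4$. Using
$z-1-\log z\le(\log z)^2+z1_{\{z>\e\}}$ and Markov's inequality, we obtain
\begin{align*}
\E_\Q[-\log Z_k]&=\E_\Q[Z_k-1-\log Z_k]\\
&\le\E_\Q(\log Z_k)^2+(Z_k\Q)(C\Lambda_k^2>N)\le C(1+t)^4N^{-2}.
\end{align*}
Summing over $k$ bounds the relative entropy of $\Q$ with respect to $\P$. By
Pinsker's inequality,
\begin{equation}\label{cav}
\|\P-\Q\|_{\TV}\le C(1+t)^2N^{-1/2}.
\end{equation}

Under $\Q$, the spins in $I$ do not enter any field. Given the couplings and
the trajectories outside $I$, the spins $X_t(i)$ and $X_t(i')$ are therefore
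independent, and $X_t(i)$ has conditional mean
$$\e^{-t}\si_i+\int_0^t\e^{-(t-u)}
\tanh\Big(\sum_{l\notin I}J_{il}X_u(l)\Big)\d u.$$
The integral is an odd function of row $i$. Rows $i$ and $i'$ have symmetric
laws, and under $\Q$ they are independent of each other and of the
trajectories outside $I$. Hence
$$\E_\Q\big[(\si_iX_t(i)-\e^{-t})(\si_{i'}X_t(i')-\e^{-t})\big]=0.$$
By \eqref{cav}, the same expectation under $\P$ is at most
$C(1+t)^2N^{-1/2}$. Sum this over $i\ne i'$ and divide by $N^2$. The terms
with $i=i'$ contribute at most $4/N$, and the lemma follows.
\end{proof}

\end{document}
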